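\documentclass[reqno,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bX}{\mathbb X}
\newcommand{\bB}{\mathbb B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fS}{\mathfrak S}
\newcommand{\Bc}{B^+_{\mathrm{cris}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Frac}{Frac}
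\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Gal}{Gal}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{On the orbits of automorphism groups in deformation spaces of $p$-divisible groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a $p$-divisible group over an algebraically closed field $k$ of characteristic $p$, and let $\Gamma$ be a closed subgroup of $\Aut(X)$. The group $\Gamma$ acts on the characteristic $p$ deformation space of $X$. We show that the local Zariski closure of the orbit of any $k[[t]]$-point is a smooth Tate-linear subvariety of a central leaf, and we compute its Lie algebra from the Dieudonn\'e module of the point. No assumption is made on $X$, $\Gamma$ or $p$. In particular, we characterize the reduced closed subschemes that are stable under an open subgroup of $\Gamma$. When $X$ is simple of prime height, every orbit of a single automorphism is either finite or locally dense in its leaf.
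\end{abstract}

\tableofcontents

\section{Introduction}

Let $p$ be a prime, $k$ an algebraically closed field of characteristic $p$ and $X$ a $p$-divisible group over $k$. Write $R\simeq k[[s_1,\dots,s_n]]$ for the ring classifying the deformations of $X$ in characteristic $p$, and $\cX$ for the universal deformation. The compact $p$-adic Lie group $\Aut(X)$ acts on $R$. The local form of the Hecke orbit problem, which goes back to Chai \cite{Ch1}, asks for the closed subschemes of $\Spec R$ stable under a given closed subgroup $\Gamma$. Two cases are understood. Inside the central leaf of the closed point, and for strongly non-trivial actions, the integral stable subschemes are Tate-linear. This is due to Chai \cite{Ch2} for $p$-divisible formal groups and to Chai and Oort \cite{CO} in general. When $X$ is connected of dimension one and $\Gamma$ is open, the only stable primes are the height ideals. This was Chai's conjecture, proved in 2026 (\cite{OA}, see also \cite{Ma}). We know of no published description for a general $X$, nor for a small group $\Gamma$ such as the one generated by a single automorphism.

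In this work we treat every $X$ and every $\Gamma$, by determining the orbit closures. Let $K=k((t))$, let $\kappa$ be an algebraic closure of $K$, and let $\cS$ be the rigid open unit polydisc over $K$ with coordinates $s_i$. A point $z\in\cS(K)$ is a local $k$-homomorphism $R\to k[[t]]$, that is, a deformation $\cX_z$ of $X$ over $k[[t]]$. Finite extensions of $K$ are again Laurent series fields, so this covers all classical points of $\cS$. Take a small ball around $z$ and a small open subgroup $\Gamma'\subset\Gamma$. The germ at $z$ of the Zariski closure of $\Gamma'z$ in the ball is independent of these choices (Lemma \ref{lem-Y}). We call it the \emph{local orbit closure} $Y(\Gamma,z)$.

Put $\bX=\cX_z\otimes\kappa$, and let $V$ be its isocrystal. The formal completion of $\cS$ at $z$, taken over $\kappa$, is the deformation space $\Def(\bX)$. Let $\fn\subset\End(V)$ be the part of negative slopes. Each Frobenius-stable Lie subalgebra $\fb\subset\fn$ defines a \emph{Tate-linear} formal subscheme $\cT(\fb)\subset\Def(\bX)$ (Definition \ref{def-T}). The largest one, $\cT(\fn)$, is the formal central leaf. If $\bX$ is ordinary, the $\cT(\fb)$ are the formal subtori of the Serre--Tate torus.

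Let $M_z$ be the Dieudonn\'e module of $\cX_z$ over $\fS=W(k)[[t]]$, and put $K_0=W(k)[1/p]$. An element of $\Lie\Gamma$ is a Frobenius-invariant endomorphism of $(M_z/tM_z)[1/p]$. It has a unique Frobenius-invariant lift to $\End(M_z)\otimes K_0[[t]]$, whose coefficients are in general unbounded. We define
\[
\fg(\Gamma,z)\subset\End(M_z)\otimes\Frac\fS
\]
to be the smallest Lie subalgebra over $\Frac\fS$ whose extension to $K_0((t))$ contains all these lifts. It is Frobenius-stable. Extending scalars along $\fS\to W(\kappa)$, $t\mapsto[t]$, gives a Lie subalgebra of $\End(V)$. Let $\fb(\Gamma,z)\subset\fn$ be its part of negative slopes.

\begin{thm}\label{thm-intro}
For every closed subgroup $\Gamma\subset\Aut(X)$ and every $z\in\cS(K)$, the germ $Y(\Gamma,z)$ is smooth, and its formal completion over $\kappa$ is $\cT(\fb(\Gamma,z))$. Its dimension is the sum of the absolute values of the slopes of $\fb(\Gamma,z)$, counted with multiplicity.
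\end{thm}

The proof has three steps. We first show that $\cT(\fb(\Gamma,z))$ converges and contains the orbit, by deforming Frobenius inside a subgroup as Faltings does in \cite[\S7]{Fa}. We then show that the monodromy of $Y(\Gamma,z)$ is bounded by its dimension. The idea is that of Gromov's open-dense orbit theorem \cite{Gr}: along a dense orbit all local invariants are constant. It takes the place of the Chai--Oort rigidity theorem, which does not apply because the stabilizer of $z$ may be trivial. Finally we bound the monodromy from below, using de Jong's reverse filtration \cite{dJ} and overconvergent hulls as in the work of Tsuzuki \cite{Ts} and D'Addezio \cite{DA}. The plan of comparing Tate-linearity with monodromy is due to Chai and Oort, and was carried out for global Hecke orbits by D'Addezio and van Hoften \cite{DvH}.

\medskip

\emph{Notation:} We write $W=W(k)$. Dieudonn\'e theory is covariant, and $D$ is the isocrystal of $X$. The Frobenius of a coefficient ring is $\sigma$, and that of a Dieudonn\'e module $M$ is $F$. The symbol $M^\otimes$ stands for a finite direct sum of modules $M^{\otimes a}\otimes(M^\vee)^{\otimes b}$. We write $\varphi$ for the Frobenius of $M^\otimes[1/p]$; thus $\varphi(u)F=Fu$ for an endomorphism $u$.

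If $P$ is an isocrystal over a perfect field, $P_\lambda$ is its part of slope $\lambda$, and $P_{<0}$, $P_{\geq\lambda}$ have the obvious meaning. We put
\[
\delta(P)=\sum_{\lambda<0}|\lambda|\dim P_\lambda .
\]
This number can only decrease when $P$ is replaced by a subobject.

A \emph{Pl\"ucker vector} of a subspace is a generator of its top exterior power. The subspace is defined over a subfield if and only if the ratios of the coordinates of this vector lie in that subfield.

\section{A little Dieudonn\'e theory}

We gather here the tools used in Section \ref{sec-main}. The group $\Gamma$ plays no role yet.

\subsection{Windows}\label{sec-win}

Let $\ell$ be a perfect field of characteristic $p$. Put $A=W(\ell)[[x_1,\dots,x_r]]$, $J=(x_1,\dots,x_r)$ and $\sigma(x_i)=x_i^p$. A \emph{window} over $A$ consists of a finite free module $M$, a submodule $\mathrm{Fil}\supset pM$ with $M/\mathrm{Fil}$ free over $A/p$, and a $\sigma$-linear map $F\colon M\to M$ such that $F(\mathrm{Fil})$ generates $pM$. Evaluation of the Dieudonn\'e crystal on $A$ is an equivalence from $p$-divisible groups over $A/p$ to windows over $A$, and the same holds for $A/J^a$ (\cite[\S\S6--7]{Lau}, in the case where the distinguished element is $p$). It commutes with base changes that respect $\sigma$. Replacing $F$ by $uF$, with $u\in\mathrm{GL}(M)$, gives another window.

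Let $\Pi_0\colon (M/JM)\otimes A\to M$ be any linear lift of the identity. The difference $\varphi^{j+1}(\Pi_0)-\varphi^j(\Pi_0)$ has entries in $p^{-j-1}J^{p^j}$. Hence
\begin{equation}\label{eq-dwork}
\Pi=\lim_{j\to\infty}\varphi^j(\Pi_0)
\end{equation}
exists. It is the unique Frobenius-equivariant lift of the identity over $W(\ell)[1/p][[x]]$, and both $\Pi$ and $\Pi^{-1}$ converge on the open unit polydisc. This is Dwork's trick. For $M_z$ we write $\Pi_z$. The lifts in the introduction are the $\Pi_zx\Pi_z^{-1}$ with $x\in\Lie\Gamma$.

\subsection{Infinitesimal automorphisms}\label{sec-aut}

In this subsection and the next, $\bX$ is any $p$-divisible group over an algebraically closed field $\kappa$ of characteristic $p$. Let $N$ be its Dieudonn\'e module, $V=N[1/p]$ and $\fn=\End(V)_{<0}$. Let $\cA_j=\underline{\Aut}(\bX[p^j])$, and let $\cA^0$ be the identity component of the affine group scheme $\cA=\varprojlim\cA_j$. We use the following facts (\cite[\S\S4.1--4.2]{CS}, \cite[Theorem A]{SW}).

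\begin{enumerate}
\item[(a)] The connected part of the sheaf $\underline{\End}(\bX)[1/p]$ is the universal cover $\tilde\cH=T_p\cH[1/p]$ of a connected $p$-divisible group $\cH$ with isocrystal $\fn$. It is a sheaf of nilpotent $\Q_p$-algebras, and $\cA^0$ is a closed subscheme of $1+p^{-j}T_p\cH$ for some $j$.
\item[(b)] A sub-isocrystal $\fb\subset\fn$ corresponds to a $p$-divisible subgroup $\cH_\fb$ of dimension $\delta(\fb)$. If $Q$ is the quotient of a perfect $\kappa$-algebra by a finitely generated ideal, the Dieudonn\'e functor identifies $\tilde\cH_\fb(Q)$ with $(\fb\otimes\Bc(Q))^{\varphi=1}$.
\item[(c)] The Tate module of a connected $p$-divisible group of dimension $d$ is the spectrum of $\kappa[x_1^{1/p^\infty},\dots,x_d^{1/p^\infty}]/(x_1,\dots,x_d)$.
\end{enumerate}

A \emph{test field} is a complete algebraically closed extension $E$ of $\kappa$ with a non-trivial real valuation that is trivial on $\kappa$. By rigidity of quasi-isogenies, $\tilde\cH_\fb(\cO_E/\varpi)$ does not depend on the nonzero element $\varpi\in\fm_E$. We denote it by $\fb(E)$.

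Decompose $\fb$ into simple summands. In a summand of slope $-a/b$, in lowest terms, choose $f\neq0$ with $\varphi^bf=p^{-a}f$, and take the vectors $f,pf,\dots,p^{a-1}f$. Altogether this gives $d=\delta(\fb)$ vectors $e_1,\dots,e_d$. Since $0<a\leq b$, the description of $B^{\varphi^b=p^a}$ in \cite[\S4.2]{FF} says that
\begin{equation}\label{eq-FF}
\fm_E^d\longrightarrow\fb(E),\qquad (y_i)\longmapsto\sum_{j\in\Z}\varphi^j\Bigl(\sum_i[y_i]e_i\Bigr)
\end{equation}
is a bijection. Moreover $\fb(E)$ spans $\fb\otimes\Frac\Bc(\cO_E/\varpi)$. Indeed, for simple $\fb$ its span is nonzero and stable under $\End(\fb,\varphi)$, and $\End(\fb,\varphi)$ spans the algebra of all linear endomorphisms of $\fb$.

The next lemma is classical; compare \cite[Chapter 6]{Se}.

\begin{lem}\label{lem-lazard}
For each $s$ there is an integer $e\geq1$ with the following property. Let $\mathfrak q$ be a nilpotent Lie $\Q$-algebra of class at most $s$, and let $U$ be a subgroup of $\exp\mathfrak q$. Then $e$ times the Lie ring generated by $\log U$ is contained in $\log U$.
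\end{lem}

\begin{proof}
Let $U_j$ be the additive span of the brackets of length at least $j$ in elements of $\log U$. We find $e_j$ with $\exp(e_jU_j)\subset U$ by descending induction, starting from $U_{s+1}=0$. Write $a\in U_j$ as a sum of such brackets, and let $\gamma_i\in U$ be the corresponding group commutators. The denominators of the Baker--Campbell--Hausdorff formula in degrees at most $s$ are bounded independently of the number of factors. So there is an integer $C$, depending only on $s$, such that
\[
\log\Bigl(\exp(-ea)\prod_i\gamma_i^{e}\Bigr)\in \tfrac eC\,U_{j+1}\qquad\text{for all }e\in\Z .
\]
We take $e_j=Ce_{j+1}$.
\end{proof}

\begin{prop}\label{prop-subgroup}
Let $\cB\subset\cA^0$ be a closed subgroup scheme whose coordinate ring is a filtered union of $\kappa$-algebras with $m$ generators. Let $\fa\subset\fn$ be the smallest sub-isocrystal with $\log\cB\subset\tilde\cH_\fa$. Then $\fa$ is a Lie subalgebra and $\delta(\fa)\leq m$.
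\end{prop}

\begin{proof}
The logarithm identifies $\cB$ with a closed subscheme of some $p^{-j}T_p\cH$. Let $\cL$ be the closed additive subgroup that it generates, that is, the schematic closure of the images of the maps $(x_1,\dots,x_r)\mapsto\sum\log x_i$ on the $\cB^r$. The images of $p^j\cL$ in the groups $\cH[p^i]$ correspond to a compatible system of finite Dieudonn\'e submodules, hence to a submodule of the Dieudonn\'e module of $\cH$. Thus $\cL$ is the Tate module of a $p$-divisible group, whose isocrystal is $\fa$.

Apply Lemma \ref{lem-lazard} to the points of $\cB$ with values in an arbitrary $\kappa$-algebra. By schematic density we obtain $e\cL\subset\log\cB$ and $e[\cL,\cL]\subset\cL$. The second inclusion shows that $\fa(E)$ is closed under brackets. Since $\fa(E)$ spans $\fa$ after extension of scalars, $\fa$ is a Lie subalgebra.

Put $d=\delta(\fa)$. By the first inclusion and (c), the coordinate ring of $\cB$ surjects onto $\kappa[x_1^{1/p^\infty},\dots,x_d^{1/p^\infty}]/(x_1,\dots,x_d)$. So there are $m$ elements of the maximal ideal of this ring which generate a subalgebra containing all the $x_i^{1/p}$. Lift them to $f_1,\dots,f_m\in\kappa[[x_1^{1/p^r},\dots,x_d^{1/p^r}]]$, for some $r\geq1$. In the quotient by $(f_1,\dots,f_m)$, the ideal $I=(x_1^{1/p},\dots,x_d^{1/p})$ satisfies $I\subset I^p$, so $I=0$. This quotient is therefore artinian, and $d\leq m$ by Krull's theorem.
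\end{proof}

\subsection{Tate-linear subschemes}

Let $E$ be a test field and $x\in\fn(E)$. Then $\exp x$ is a self-quasi-isogeny of $\bX_{\cO_E/\varpi}$ which is the identity modulo $\fm_E$. The pair $(\bX_{\cO_E},\exp x)$ is a point of the Rapoport--Zink space of $\bX$ \cite{RZ} that specializes to the base point. The formal neighbourhood of the base point in characteristic $p$ is $\Def(\bX)$. We thus obtain a point $q(x)\in\Def(\bX)(\cO_E)$.

\begin{defn}\label{def-T}
For a $\varphi$-stable Lie subalgebra $\fb\subset\fn$, let $\cT(\fb)$ be the closed formal subscheme of $\Def(\bX)$ cut out by the functions that vanish on $q(\fb(E))$ for all test fields $E$.
\end{defn}

This description by orbits of unipotent groups is the point of view of \cite{CS} and \cite{DvH}. We prove below the properties that we need.

\begin{lem}\label{lem-alg}
Let $\fg\subset\End(V)$ be a $\varphi$-stable Lie subalgebra, and let $\bar\fg$ be the smallest algebraic Lie algebra containing it. Then $\bar\fg_{<0}=\fg_{<0}$.
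\end{lem}

\begin{proof}
The algebraic hull of $\fg_0$ has slope zero and normalizes each $\fg_\lambda$. Its sum with $\fg$ is therefore a Lie algebra. The elements of $\fg_\lambda$ are nilpotent for $\lambda\neq0$, so this sum is spanned by algebraic subalgebras. It is then algebraic \cite[\S7]{Bo}, and so equals $\bar\fg$.
\end{proof}

Fix such a $\fg$, and put $\fg^\circ=\fg\cap\End(N)$, $\fb=\fg_{<0}$ and $d=\delta(\fg)$. For $\xi=(\xi_1,\dots,\xi_r)\in(p^2\fg^\circ)^r$, consider the constant window $N[[y_1,\dots,y_r]]$ with its Frobenius replaced by $\exp(\sum y_i\xi_i)F$. Let
\[
\Psi_\xi\colon\Spf\kappa[[y_1,\dots,y_r]]\longrightarrow\Def(\bX)
\]
be its classifying map.

\begin{prop}\label{prop-T}
There is an integer $c\geq2$ for which the following hold.
\begin{enumerate}
\item[(i)] For every $r$ and every $\xi\in(p^c\fg^\circ)^r$, the map $\Psi_\xi$ factors through $\cT(\fb)$.
\item[(ii)] The formal scheme $\cT(\fb)$ is integral of dimension $d$.
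\item[(iii)] The set of $\xi\in(p^c\fg^\circ)^d$ for which $\Psi_\xi$ is finite is non-empty and $p$-adically open.
\end{enumerate}
\end{prop}

\begin{proof}
(i) The ring $\kappa[[y]]$ embeds continuously in the ring of integers of a test field. So it is enough to consider a nonzero point $y\in\fm_E^r$. Let $\varpi$ generate the ideal $(y_1,\dots,y_r)$ of $\cO_E$. Put $\zeta=\sum[y_i]\xi_i$ and $u=\exp\zeta$. The $p$-divisible group $\mathcal Y$ at this point has Dieudonn\'e module $(N\otimes W(\cO_E),uF)$.

The operator $1-\varphi$ has a bounded inverse on $(\fg^\circ\otimes W(\fm_E))[1/p]$, with a bound independent of $E$. The inverse is $-\sum_{j<0}\varphi^j$ in negative slopes and $\sum_{j\geq0}\varphi^j$ in the other slopes. In slope zero this last series converges for the weak topology. The equation $\log(\exp(\eta)\exp(-\varphi\eta))=\zeta$ has the form
\[
\eta=(1-\varphi)^{-1}\bigl(\zeta+\text{brackets of length}\geq2\text{ in }\eta\text{ and }\varphi\eta\bigr).
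\]
For $c'$ large, and then $c$ large, the right side is a contraction of $p^{c'}\fg^\circ\otimes W(\fm_E)$. Let $\eta$ be its fixed point and $h=\exp\eta$. Then $uF=hFh^{-1}$. By Dieudonn\'e theory over perfect valuation rings \cite{Be}, $h$ defines an isomorphism $\bX_{\cO_E}\simeq\mathcal Y$. It is the identity modulo $\fm_E$.

As a deformation, $\mathcal Y$ also comes with an isomorphism $\rho\colon\bX_{\cO_E/\varpi}\simeq\mathcal Y_{\cO_E/\varpi}$. By Dwork's trick, its matrix over $\Bc(\cO_E/\varpi)$ is
\[
\pi=u\,\varphi(u)\,\varphi^2(u)\cdots .
\]
The automorphism $h^{-1}\rho$ is trivial modulo the nil ideal $\fm_E/\varpi$, so it lies in $\cA^0(\cO_E/\varpi)$. Hence $x(y)=\log(h^{-1}\pi)$ lies in $\fn(E)$, and $\Psi_\xi(y)=q(x(y))$. Both $h$ and $\pi$ are points of the connected algebraic group with Lie algebra $\bar\fg$. So $x(y)$ also lies in $\bar\fg\otimes\Bc$. By Lemma \ref{lem-alg}, $x(y)\in\fb(E)$.

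(ii) Take $\xi=(e_1,\dots,e_d)$ as in \eqref{eq-FF}, multiplied by a power of $p$ so that its entries lie in $p^c\fg^\circ$. Then $\zeta$, $\eta$ and $\log\pi$ all have values in $\fb$. Brackets add slopes, so for each slope $\lambda$ of $\fb$ we get
\[
x(y)_\lambda=\sum_{j\in\Z}\varphi^j(\zeta_\lambda)+\bigl(\text{a term depending only on the }\zeta_\mu\text{ with }\lambda<\mu<0\bigr).
\]
By \eqref{eq-FF} and descending induction on $\lambda$, the map $y\mapsto x(y)$ is a bijection $\fm_E^d\to\fb(E)$. The ideal of $\cT(\fb)$ is therefore the kernel of $\Psi_\xi^*$, which is prime.

Suppose that $\Psi_\xi(y)$ is the trivial deformation. Then $\exp x(y)$ lifts to an automorphism of $\bX_{\cO_E}$. Such an automorphism is constant, since $\Aut(\bX_E)=\Aut(\bX)$, and so it is the identity. Thus $y=0$. It follows that the closed fibre of $\Psi_\xi$ has dimension zero. So $\Psi_\xi$ is finite and $\dim\cT(\fb)=d$.

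(iii) We have just seen that the set is non-empty. Let $\xi$ belong to it, and let $\Pi_\xi$ be the matrix \eqref{eq-dwork} of its window. Modulo $J^a$, the matrix $\Pi_{\xi'}\Pi_\xi^{-1}$ depends continuously on $\xi'$. For $\xi'$ near $\xi$ it is congruent to $1$ modulo $p$, so it is an isomorphism of windows modulo $J^a$. Then $\Psi_{\xi'}\equiv\Psi_\xi$ modulo $(y)^a$. If $a$ is large, $\Psi_{\xi'}$ is finite by Nakayama's lemma.
\end{proof}

\subsection{Some results on overconvergent series}\label{sec-series}

Fix $m\geq0$ and write $x=(t,\tau_1,\dots,\tau_m)$. Choose $w=(1,w_1,\dots,w_m)$ with $0<w_i<1$ and with entries linearly independent over $\Q$. Put
\[
\Delta_0=\Z^{m+1},\qquad\Delta_1=\Z[1/p]\times\Z^m,\qquad\Delta_2=\Z[1/p]^{m+1}.
\]
For a formal series $f=\sum_{\alpha\in\Delta_i}c_\alpha x^\alpha$ with $c_\alpha\in K_0$, an integer $j$ and a real $\rho>0$, set
\[
v_j(f)=\inf\{w\cdot\alpha: v_p(c_\alpha)\leq j\},\qquad v^\rho(f)=\inf_\alpha\bigl(v_p(c_\alpha)+\rho\,w\cdot\alpha\bigr).
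\]

Let $\cE_i$ consist of the series with bounded coefficients such that, for all $j$ and $C$, only finitely many $\alpha$ satisfy $v_p(c_\alpha)\leq j$ and $w\cdot\alpha\leq C$. It is a complete discretely valued field with uniformizer $p$. Its residue field $\Lambda_i$ is complete for the monomial valuation with weights $w$. The field $\Lambda_0$ is the completion of $\Frac k[[x]]$, and $\Lambda_2$ is the completed perfection of both $\Lambda_0$ and $\Lambda_1$. We have $\cE_2=W(\Lambda_2)[1/p]$, the $x^\alpha$ being Teichm\"uller elements. In these terms, $v_j(f)$ is the least valuation of the Teichm\"uller digits of $f$ of index at most $j$.

Let $\cR_i$ consist of the series with $v_p(c_\alpha)+\rho\,w\cdot\alpha\to\infty$ for all small $\rho$. The $v^\rho$ are valuations, so $\cR_i$ is a domain. The series in $\cR_i$ with bounded coefficients form a dense subfield $\cE_i^\dagger$ of $\cE_i$. It is also cut out in $\cE_i$ by the condition $v_j(f)\geq-O(j)$. Fix an algebraic closure $\bar\Lambda$ of $\Lambda_2$. The same condition defines the usual subfield of overconvergent elements of $W(\bar\Lambda)[1/p]$.

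An isometric $k$-automorphism of $\Lambda_2$ preserves the $v_j$, hence also $v^\rho=\inf_j(j+\rho v_j)$. It therefore acts on $\cE_2^\dagger$ and, by continuity, on $\cR_2$.

Let $S$ be a subset of $\cE_i^r$ or of $\cR_i^r$. Its \emph{hull} over $\cE_i^\dagger$ is the common kernel in $(\cE_i^\dagger)^r$ of the linear forms over $\cE_i^\dagger$ that vanish on $S$.

\begin{lem}\label{lem-hull}
The hull of $S$ over $\cE_2^\dagger$ is obtained from its hull over $\cE_i^\dagger$ by extension of scalars.
\end{lem}

\begin{proof}
Write a linear form over $\cE_2^\dagger$ as $l=\sum_\beta x^\beta l_\beta$, where $\beta$ runs over representatives of $\Delta_2/\Delta_i$ and $l_\beta$ is defined over $\cE_i^\dagger$. A vector with exponents in $\Delta_i$ is killed by $l$ if and only if it is killed by every $l_\beta$. So $l$ vanishes on $S$ if and only if it vanishes on the hull of $S$ over $\cE_i^\dagger$.
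\end{proof}

The following is de Jong's reverse filtration \cite{dJ}. We give the proof for our fields.

\begin{lem}\label{lem-reverse}
Let $P$ be a finite-dimensional $\cE_2^\dagger$-vector space with a $\sigma$-linear bijection $\varphi$. For every $\lambda$, the subspace $(P\otimes\cE_2)_{\geq\lambda}$ is defined over $\cE_2^\dagger$.
\end{lem}

\begin{proof}
Passing to an exterior power, we may assume that the subspace is a line whose slope $a\in\Z$ is the largest slope of $P$. The operator $\psi=p^a\varphi^{-1}$ has non-negative slopes, so it preserves a lattice in $P\otimes\cE_2$. By density this lattice has a basis in $P$. The matrix $B$ of $\psi$ in this basis is integral and overconvergent. Over $W(\bar\Lambda)$ the line has an integral generator $y$ with $y=B\sigma^{-1}(y)$. Then $v_j(y)\geq v_j(B)+v_j(y)/p$, so $y$ is overconvergent. The ratios of its coordinates are overconvergent and lie in $\cE_2$, hence in $\cE_2^\dagger$.
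\end{proof}

Now let $M$ be the window of a deformation of $X$ over $k[[x]]$. The matrix \eqref{eq-dwork} is an isomorphism $\Pi\colon D^\otimes\otimes\cR_0\simeq M^\otimes\otimes\cR_0$.

\begin{lem}\label{lem-constant}
Let $P\subset M^\otimes\otimes\cE_i^\dagger$ be a $\varphi$-stable subspace.
\begin{enumerate}
\item[(i)] If $i=1$, then $\Pi^{-1}P$ has a Pl\"ucker vector over $\cR_1$ that does not involve $\tau$.
\item[(ii)] If $i=0$, then $P$ comes from a direct summand of $M^\otimes[1/p]$ over $W[[x]][1/p]$. On the open polydisc this summand is spanned by $\Pi P_0$, for a $K_0$-subspace $P_0\subset D^\otimes$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $f$ be a Pl\"ucker vector of $\Pi^{-1}P$ with entries in $\cR_1$. Its line is $\varphi$-stable, and the Frobenius of $D$ has a constant matrix. So $f$ is proportional to $\varphi^j(f)$, in which all exponents of $\tau$ are divisible by $p^j$. Fix $\beta\in\Z^m$, and let $f^{(j)}$ be the part of $f$ whose $\tau$-exponents are congruent to $\beta$ modulo $p^j$. Separating exponents in $f\wedge\varphi^j(f)=0$ gives $f^{(j)}\wedge\varphi^j(f)=0$, and so $f^{(j)}\wedge f=0$. Letting $j\to\infty$, we find that the coefficient of $\tau^\beta$ in $f$ is proportional to $f$. It is nonzero for some $\beta$.

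(ii) The same argument, applied to all the variables, shows that $\Pi^{-1}P$ comes from a subspace $P_0\subset D^\otimes$. Let $f_0$ be a Pl\"ucker vector of $P_0$ and put $f=\Pi f_0$. Write $f=\theta y$, where $y$ is a Pl\"ucker vector of $P$ over $\cE_0^\dagger$ with one coordinate equal to $1$. Then $\theta\in\cR_0$, and $\theta$ is a unit because $\Pi$ is invertible. The functions $\rho\mapsto v^\rho(\theta^{\pm1})$ are concave and opposite, hence affine. So they stay bounded as $\rho\to0$, and $\theta$ has bounded coefficients.

The entries of $f$ are therefore power series with bounded coefficients, that is, elements of $W[[x]][1/p]$. They have no common zero on the open polydisc, whose points are the maximal ideals of this ring. So $f$ defines a $W[[x]][1/p]$-point of the Grassmannian.
\end{proof}

\section{The main result}\label{sec-main}

Fix $\Gamma$ and $z$, and keep the notation of the introduction. The Kodaira--Spencer map of $\cX$ is an isomorphism everywhere on $\Spec R$, which justifies identifying the completion of $\cS$ at $z$ with $\Def(\bX)$. Write $\fg=\fg(\Gamma,z)$ and $\fb=\fb(\Gamma,z)$. The span of $\varphi(\fg)$ is a Lie algebra of the same dimension as $\fg$, and it also contains the lifts of $\Lie\Gamma$. So $\fg$ is $\varphi$-stable, as claimed earlier. We restate Theorem \ref{thm-intro}.

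\begin{thm}\label{thm-main}
The germ $Y(\Gamma,z)$ is smooth of dimension $\delta(\fb)$, and its formal completion over $\kappa$ is $\cT(\fb)$.
\end{thm}

We begin by choosing a good representative of the germ. For $a\geq1$, let $\bB_a\subset\cS$ be the closed ball of radius $|t|^a$ around $z$. The elements of $\Gamma$ acting trivially on $R/\fm_R^{a+1}$ form a subgroup $\Gamma_a$, which is open by rigidity of quasi-isogenies. It preserves $\bB_a$.

\begin{lem}\label{lem-Y}
After replacing $\Gamma$ by an open subgroup, we can find $a$ and a $\Gamma$-stable closed subspace $Y=\mathrm{Sp}\,K\langle\tau_1,\dots,\tau_m\rangle$ of $\bB_a$, with origin $z$, such that:
\begin{enumerate}
\item[(i)] $g\tau_i\equiv\tau_i$ modulo $t$ for all $g\in\Gamma$;
\item[(ii)] for $a'\geq a$, the orbit of $z$ under any open subgroup of $\Gamma_{a'}$ is Zariski dense in $Y\cap\bB_{a'}$;
\item[(iii)] an element of $L=\Frac K\langle\tau\rangle$ fixed by an open subgroup of $\Gamma$ lies in $K$.
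\end{enumerate}
\end{lem}

\begin{proof}
Choose $a$ and an open subgroup $\Gamma'\subset\Gamma_a$ so that the Zariski closure of $\Gamma'z$ in $\bB_a$ has the least possible dimension $m$ at $z$. The regular locus of this reduced affinoid is open and dense. It meets the orbit, so by homogeneity it contains $z$. As $z$ is rational, the closure is smooth at $z$. After increasing $a$ and permuting the coordinates, its intersection $Y$ with $\bB_a$ is a polydisc with coordinates $\tau_i=(s_i-s_i(z))/t^a$, $1\leq i\leq m$. Replace $\Gamma$ by $\Gamma'\cap\Gamma_a$. Then (i) is clear and (ii) follows from the minimality of $m$. An invariant meromorphic function is constant on a dense orbit, which gives (iii).
\end{proof}

This replacement does not change $\Lie\Gamma$. The germ of $Y$ is $Y(\Gamma,z)$, and it is smooth. Let $\hat Y$ be its formal completion over $\kappa$.

\begin{prop}\label{prop-upper}
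We have $\hat Y\subset\cT(\fb)$.
\end{prop}

\begin{proof}
Put $\fg^+=\fg\cap\End(M_z)$. This is a saturated submodule, hence reflexive, hence free over $\fS$. Let $(\epsilon_j)$ be a basis. We apply Proposition \ref{prop-T} to $\fg\otimes W(\kappa)[1/p]$, for which $\fg^\circ=\fg^+\otimes W(\kappa)$. It gives an integer $c$.

We first show that $\cT(\fb)$ is defined by convergent equations. Put $d=\delta(\fb)$. By part (iii) of the proposition, we can choose $\xi_1,\dots,\xi_d$ with $\Psi_\xi$ finite and with finite expansions
\[
\xi_i=\sum_{j,l}p^{c+l}[b_{ijl}]\epsilon_j,\qquad b_{ijl}\in\kappa,\quad l\geq0 .
\]
Let $K'$ be a finite extension of $K$ containing the $b_{ijl}$. Introduce variables $y_{ijl}$, and consider the window $M_z[[y_{ijl}]]$ with Frobenius $\exp(\sum p^{c+l}y_{ijl}\epsilon_j)F$. It is classified by a homomorphism $R\to k[[t,y_{ijl}]]$. Substituting $y_{ijl}=b_{ijl}y_i$ gives a homomorphism of rings of convergent power series
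\[
K'\{s-s(z)\}\longrightarrow K'\{y_1,\dots,y_d\}.
\]
The substitution has the $\sigma$-equivariant lift $y_{ijl}\mapsto[b_{ijl}]y_i$, so the completion of this homomorphism over $\kappa$ is $\Psi_\xi^*$. The homomorphism is thus quasi-finite, hence finite by Weierstrass preparation. Let $I$ be its kernel. By flatness of completion, $I$ generates the kernel of $\Psi_\xi^*$, which is a prime of dimension $d$. By parts (i) and (ii) of the proposition, this prime is the ideal of $\cT(\fb)$. Fix $a'\geq a$ such that a finite set of generators of $I$ converges on $\bB_{a'}$.

We now join $z$ to the nearby points of its orbit by discs. For $x\in\Lie\Gamma$ we have $\Pi_zx\Pi_z^{-1}\in\fg^+\otimes K_0[[t]]$. Choose $\tilde x\in\fg^+[1/p]$ congruent to it modulo $t^{a'}$ and depending $\Q_p$-linearly on $x$. Then $\varphi\tilde x\equiv\tilde x$ modulo $t^{a'}$. If $x$ is small, $\tilde x$ and $\varphi\tilde x$ lie in $p^c\fg^+$. Put $g=\exp x\in\Gamma$ and $h=\exp\tilde x$. By the Baker--Campbell--Hausdorff formula,
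\[
hFh^{-1}=\exp(\tilde x)\exp(-\varphi\tilde x)F=\exp(t\xi')F\qquad\text{with }\xi'\in t^{a'-1}p^c\fg^+ .
\]
The automorphism $h$ is congruent to $1$ modulo $p$ and to $g$ modulo $t$. So the window $M_z$ with Frobenius $hFh^{-1}$ is that of the point $gz$.

Let $\psi\colon R\to k[[t,y]]$ classify the window $M_z[[y]]$ with Frobenius $\exp(y\xi')F$. It specializes to $z$ at $y=0$ and to $gz$ at $y=t$. It is congruent to $z$ modulo $(t,y)^{a'}$, so it maps the disc $|y|\leq|t|$ into $\bB_{a'}$. Its formal germ at $y=0$ is $\Psi_{\xi'}$, which factors through $\cT(\fb)$. The generators of $I$ therefore vanish on the whole disc, and in particular at $gz$. This holds for all $g$ near $1$. By Lemma \ref{lem-Y}(ii), $I$ vanishes on $Y\cap\bB_{a'}$.
\end{proof}

It remains to prove that $m\geq\delta(\fb)$. Let $\bar L\supset\kappa$ be an algebraic closure of $L$. The ring $L\otimes_K\kappa$ is a field; let $L_s\subset\bar L$ be its separable closure. The $\tau_i$ form a $p$-basis of $L_s$, and $\bar L$ is the perfection of $L_s$. Hence
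\[
Q:=\bar L\otimes_{L_s}\bar L\simeq\bar L[\varepsilon_1^{1/p^\infty},\dots,\varepsilon_m^{1/p^\infty}]/(\varepsilon_1,\dots,\varepsilon_m).
\]

The fibres of $\cX$ along the orbit are all isomorphic. For each $j$, the image of $\underline{\mathrm{Isom}}(\cX_z[p^j],\cX[p^j])$ in $\Spec K\langle\tau\rangle$ is thus constructible and dense, and it contains the generic point. Over an algebraically closed field, a $p$-divisible group is determined by its $p^j$-torsion for $j$ large \cite[\S1]{Oo}. So there is an isomorphism $\iota\colon\bX_{\bar L}\simeq\cX_{\bar L}$. Put
\[
\gamma=(p_1^*\iota)^{-1}\circ p_2^*\iota\in\cA^0(Q).
\]
Let $\fa\subset\fn$ be the smallest sub-isocrystal with $\log\gamma\in\tilde\cH_\fa(Q)$. The next proposition is the key point.

\begin{prop}\label{prop-homog}
The isocrystal $\fa$ is a Lie subalgebra of $\fn$, and $\delta(\fa)\leq m$.
\end{prop}

\begin{proof}
Let $\cB_j\subset\cA_{j,\bar L}$ be the schematic image of $(p_1,\gamma)\colon\Spec Q\to\Spec\bar L\times_\kappa\cA_j$. Let $\iota_j$ be the restriction of $\iota$ to the $p^j$-torsion. It lies over a closed point $\Spec L_j$ of the Isom scheme over $L_s$. Composition with $\iota_j^{-1}$ identifies $\Spec(L_j\otimes_{L_s}\bar L)$ with $\cB_j$. The extension $L_j/L_s$ is finite and purely inseparable, so it is generated by a $p$-basis of $L_j$, which has $m$ elements. Thus $\cB_j$ is finite and local, of embedding dimension at most $m$.

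We claim that $\cB_j$ is defined over $\kappa$. Let $\tilde\Gamma$ be the group of pairs consisting of an element of $\Gamma$ and a $\kappa$-automorphism of $\bar L$ extending its action on $L$. This group surjects onto $\Gamma$. Since $\cX$ is $\Gamma$-equivariant, $\tilde\Gamma$ acts on the set of all isomorphisms $\bX_{\bar L}\simeq\cX_{\bar L}$. These form a torsor under $\Aut(\bX)$, so they have only finitely many restrictions to the $p^j$-torsion. The stabilizer of $\iota_j$ therefore has finite index in $\tilde\Gamma$. Its image $\Gamma'$ in $\Gamma$ has finite index, and so is open.

This stabilizer preserves $\cB_j$. Hence it fixes every element $f$ of the minimal field of definition of $\cB_j$ over $\kappa$. The minimal polynomial of $f$ over $L\otimes_K\kappa$ is then fixed by $\Gamma'$. By Lemma \ref{lem-Y}(iii) its coefficients lie in $\kappa$. So $f\in\kappa$, which proves the claim.

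Passing to the limit, we get a closed subscheme $\cB\subset\cA^0$ such that $\cB_{\bar L}$ is the schematic image of $(p_1,\gamma)$. In particular $\gamma\in\cB(Q)$. Over $Q'=\bar L\otimes_{L_s}\bar L\otimes_{L_s}\bar L$ we have the cocycle relation
\[
\gamma_{12}^{-1}\gamma_{13}=\gamma_{23}\in\cB(Q').
\]
The map $(p_1,\gamma_{12},\gamma_{13})\colon\Spec Q'\to(\cB\times\cB)_{\bar L}$ is schematically dominant, because it is the product over the field $\bar L$ of two schematically dominant maps. So $\cB$ is stable under $(x,y)\mapsto x^{-1}y$, and it is a subgroup scheme. Proposition \ref{prop-subgroup} now applies.
\end{proof}

Changing $\iota$ conjugates $\gamma$ and $\fa$ by the same element of $\Aut(\bX)$. So $\iota\fa\iota^{-1}$ does not depend on $\iota$. By transport of structure, it is preserved by every automorphism of $(\bar L,\cX_{\bar L})$ lying over an element of $\Gamma$, and in particular by $\Aut(\bar L/L)$.

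The inclusion $Y\subset\cS$ is given by a homomorphism $R\to k[[t]]\langle\tau\rangle\subset k[[t,\tau]]$. Let $M$ be the corresponding window over $W[[t,\tau]]$, and $\Pi$ its matrix \eqref{eq-dwork}. At $\tau=0$ they give $M_z$ and $\Pi_z$. We use the fields of \S\ref{sec-series}. We have $L\subset\Lambda_0$, and we embed $\bar L$ in $\bar\Lambda$.

By Lemma \ref{lem-Y}(i) and the inequalities $w_i<1$, the group $\Gamma$ acts isometrically on $\Lambda_2$. It acts semilinearly on $M\otimes W(\cO_{\Lambda_2})$, which is the Dieudonn\'e module of $\cX$ over $\cO_{\Lambda_2}$. Hence it acts on $M\otimes\cE_2^\dagger$ and on $M\otimes\cR_2$. We claim that
\begin{equation}\label{eq-equiv}
\Pi\colon D\otimes\cR_2\simeq M\otimes\cR_2\quad\text{is $\Gamma$-equivariant,}
\end{equation}
where $\Gamma$ acts diagonally on the left. Let $\varpi$ be the variable of least weight. Over $\cO_{\Lambda_2}/\varpi$ the group $\cX$ is equivariantly isomorphic to the constant group $X$. So a lift $\Pi_0$ as in \eqref{eq-dwork} satisfies $g(\Pi_0)\equiv\Pi_0$ modulo $[\varpi]$. Then $\varphi^j(g(\Pi_0)-\Pi_0)$ has entries in $p^{-j}[\varpi]^{p^j}W(\cO_{\Lambda_2})$, and it tends to $0$ for every $v^\rho$. This gives \eqref{eq-equiv}.

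\begin{lem}\label{lem-descent}
Let $U$ be an isoclinic component of the space of $\fa$-invariants in some $V^\otimes$. The span of $\iota(U)$ in $M^\otimes\otimes W(\bar\Lambda)[1/p]$ comes from a subspace $S\subset M^\otimes\otimes\cE_1$, and $S\otimes\cE_2$ is $\Gamma$-stable.
\end{lem}

\begin{proof}
Let $\Lambda_s\subset\bar\Lambda$ be the separable closure of $\Lambda_1$. It contains $L_s$, because $\Lambda_1$ contains $L$ and the perfection of $K$. Let $\cO\subset W(\bar\Lambda)$ be the ring of integers of the completed maximal unramified extension of $\cE_1$. Its residue field is $\Lambda_s$, and it contains $W(\kappa)$. Let $C$ be the $p$-adic completion of $W(\bar\Lambda)\otimes_\cO W(\bar\Lambda)$. It has no $p$-torsion, and $C/p=\bar\Lambda\otimes_{\Lambda_s}\bar\Lambda$ is a $Q$-algebra. So $C$ receives a map from $A_{\mathrm{cris}}(Q)$.

By \S\ref{sec-aut}(b), the matrix of $\gamma$ on the Dieudonn\'e crystal evaluated at $C$ lies in $\exp(\fa\otimes C[1/p])$. It therefore fixes each $u\in U$. This says that the two pullbacks of $\iota(u)$ to $M^\otimes\otimes C[1/p]$ agree. By faithfully flat descent modulo each power of $p$, we get $\iota(u)\in M^\otimes\otimes\cO[1/p]$.

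So the span of $\iota(U)$ is defined over $\cO[1/p]$. It depends only on $\iota\fa\iota^{-1}$, the tensor construction and the slope. Hence it is stable under $\Gal(\bar\Lambda/\Lambda_2)=\Gal(\Lambda_s/\Lambda_1)$, and it is defined over $\cE_1$. It is stable under $\Gamma$ for the same reason.
\end{proof}

\begin{prop}\label{prop-lower}
We have $\delta(\fb)\leq\delta(\fa)$.
\end{prop}

\begin{proof}
Let $\fh\subset\End(M)\otimes\cE_0^\dagger$ be the Lie algebra generated by the hull of $\Pi(\Lie\Gamma)\Pi^{-1}$. It is $\varphi$-stable, by the argument given for $\fg$. We prove that $\delta(\fb)\leq\delta(\fh\otimes\cE_2)\leq\delta(\fa)$.

By Lemma \ref{lem-constant}(ii), $\fh$ comes from a $\varphi$-stable direct summand $\fh'$ of $\End(M)[1/p]$. This summand is a Lie subalgebra, and it contains $\Pi(\Lie\Gamma)\Pi^{-1}$ on the open polydisc. Setting $\tau=0$, we see that $\fh'|_{\tau=0}\otimes\Frac\fS$ contains $\fg$. Let $(f_i)$ be a finite set of generators of $\bigwedge^r\fh'$. The least slope of $\bigwedge^r\fh\otimes\cE_2$ is
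\[
\lim_{j\to\infty}\frac1j\min_iv_p(\varphi^jf_i),
\]
where $v_p$ is taken in $\bigwedge^r\End(M)$. The same formula computes the least slope over $\kappa$ after setting $\tau=0$, and this specialization can only increase $v_p$. For any isocrystal, $-\delta$ is the least slope occurring in its exterior powers. This proves the first inequality.

For the second, take $U$ and $S$ as in Lemma \ref{lem-descent}, of slope $\lambda$. Let $P$ be the hull of $S$ over $\cE_2^\dagger$. It is stable under $\varphi$ and $\Gamma$, and it is defined over $\cE_1^\dagger$ by Lemma \ref{lem-hull}. By Lemma \ref{lem-constant}(i), $\Pi^{-1}P$ has a Pl\"ucker vector whose entries do not involve $\tau$. These entries are fixed by $\Gamma$. By \eqref{eq-equiv}, $\Pi^{-1}P$ is therefore stable under the \emph{linear} action of $\Gamma$ on $D^\otimes$, and so under $\Lie\Gamma$.

The stabilizer of $P$ in $\End(M)\otimes\cE_2^\dagger$ is thus a Lie algebra that contains $\Pi(\Lie\Gamma)\Pi^{-1}$ after extension of scalars. By Lemma \ref{lem-hull} it contains $\fh$. On the other hand, Lemma \ref{lem-reverse} and the minimality of $P$ show that all slopes of $P\otimes\cE_2$ are at least $\lambda$. The elements of $(\fh\otimes\cE_2)_{<0}$ preserve $P\otimes\cE_2$ and send $S$ into slopes less than $\lambda$. So they kill $S$.

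As this holds for every $U$, they kill the invariants of $\iota\fa\iota^{-1}$ in every $M^\otimes\otimes W(\bar\Lambda)[1/p]$. The group $\exp\fa$ is unipotent and has no non-trivial character. By Chevalley's theorem \cite[\S5]{Bo}, it is the stabilizer of a vector in some $V^\otimes$. Hence $(\fh\otimes\cE_2)_{<0}$ lies in the span of $\iota\fa\iota^{-1}$, and the second inequality follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
By Lemma \ref{lem-Y} and Proposition \ref{prop-upper}, $\hat Y$ is a smooth closed formal subscheme of $\cT(\fb)$, of dimension $m$. By Propositions \ref{prop-homog} and \ref{prop-lower},
\[
m\geq\delta(\fa)\geq\delta(\fb).
\]
By Proposition \ref{prop-T}(ii), $\cT(\fb)$ is integral of dimension $\delta(\fb)$. Hence $m=\delta(\fb)$ and $\hat Y=\cT(\fb)$.
\end{proof}

\section{Applications}

\begin{cor}\label{cor-stable}
Let $\Gamma\subset\Aut(X)$ be a closed subgroup and $Z\subset\Spec R$ a reduced closed subscheme. Then $Z$ is stable under an open subgroup of $\Gamma$ if and only if, for every $z\in\cS(K)$ that factors through $Z$, the ideal of $Z$ vanishes on $\cT(\fb(\Gamma,z))$.
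\end{cor}

\begin{proof}
By Theorem \ref{thm-main}, the condition at $z$ means that $\Gamma'z\subset Z$ for some open subgroup $\Gamma'$. So it is necessary.

Conversely, let $(\Gamma^{(j)})$ be a decreasing sequence of open subgroups forming a basis at $1$, and put $Z_j=\bigcap_{g\in\Gamma^{(j)}}g^{-1}Z$. Every $z$ that factors through $Z$ factors through some $Z_j$. Let $Z'$ be an irreducible component of $Z$, of dimension $r$. If $r=0$ it is the closed point, which is fixed by $\Gamma$. Otherwise, choose a finite and generically \'etale map $Z'\to\Spec k[[y_1,\dots,y_r]]$, and a $k[[t]]$-point of $Z'$ whose generic point lies in the \'etale locus. By Hensel's lemma, the images of the nearby $k[[t]]$-points fill a ball in $(tk[[t]])^r$. A proper closed subset of $Z'$ maps into the zero set of a nonzero power series in $y$, which is nowhere dense in this ball. By Baire's theorem, $Z'\subset Z_j$ for some $j$. There are finitely many components, so $Z=Z_j$ for $j$ large.
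\end{proof}

\begin{cor}
Let $\bar\Gamma$ be the set of elements of $\Aut(X)$ lying in the Zariski closure of $\Gamma$ in the algebraic $\Q_p$-group $\End(X)[1/p]^\times$. Then $Y(\Gamma,z)=Y(\bar\Gamma,z)$ for every $z\in\cS(K)$.
\end{cor}

\begin{proof}
The Lie algebra of $\bar\Gamma$ is the algebraic hull of $\Lie\Gamma$, and algebraic hulls commute with extension of the field. So $\fg(\bar\Gamma,z)$ lies between $\fg(\Gamma,z)$ and its algebraic hull. By Lemma \ref{lem-alg}, $\fb(\bar\Gamma,z)=\fb(\Gamma,z)$.
\end{proof}

We turn to a single automorphism $g\in\Aut(X)$, and take for $\Gamma$ the closure of $g^\Z$. The orbits of $g^\Z$ and of $\Gamma$ have the same Zariski closure. We say that the orbit of $z$ is \emph{locally dense in its leaf} if the completion of $Y(\Gamma,z)$ is $\cT(\fn)$. When $\bX$ is ordinary, $\cT(\fn)=\Def(\bX)$, and this implies that no nonzero element of $R$ vanishes on the orbit.

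\begin{cor}
Suppose that the space of trace zero elements of $\End(M_z)\otimes\Frac\fS$ has no proper nonzero $\varphi$-stable subspace. If no positive power of $g$ is a scalar, the orbit of $z$ under $g$ is locally dense in its leaf.
\end{cor}

\begin{proof}
The projection of $\fg(\Gamma,z)$ to the trace zero part is nonzero and $\varphi$-stable, so it is the whole of that part. The scalars have slope zero. Hence $\fb(\Gamma,z)=\fn$.
\end{proof}

For some groups $X$ no hypothesis on $z$ or $g$ is needed.

\begin{cor}
Suppose that $X$ is simple up to isogeny, of prime height $h$ and of any dimension. Let $g\in\Aut(X)$ and $z\in\cS(K)$. Then either $z$ is periodic under $g$, or its orbit is locally dense in its leaf.
\end{cor}

\begin{proof}
The algebra $\mathcal D=\End(X)[1/p]$ is a central division algebra of degree $h$ over $\Q_p$, and $\End(D)=\mathcal D\otimes K_0$. The fibre of $\fg=\fg(\Gamma,z)$ at $t=0$ is $\varphi$-stable, so it is spanned by a Lie subalgebra $\mathfrak l\subset\mathcal D$. By \eqref{eq-dwork}, $\fg\otimes K_0((t))$ is spanned by $\Pi_z\mathfrak l\,\Pi_z^{-1}$.

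If $\mathfrak l$ is abelian, it lies in a subfield of $\mathcal D$. Then $\fg$ contains no nonzero nilpotent element over any field. So $\fb(\Gamma,z)=0$, an open subgroup of $\Gamma$ fixes $z$, and $z$ is periodic.

Otherwise $\mathfrak l$ generates $\mathcal D$ as an algebra, since $h$ is prime. It then acts absolutely irreducibly on $D$, so it is reductive with scalar centre. Its derived algebra $\mathfrak s$ is absolutely simple, again because $h$ is prime. It has no nonzero nilpotent element, so it is anisotropic. By Kneser's theorem \cite{Kn}, $\mathfrak s\simeq\mathfrak{sl}_1(\mathcal D')$ for a central division algebra $\mathcal D'$ over $\Q_p$, of some degree $e$. We have $e\leq h$, as $\mathfrak s$ has a faithful representation of dimension $h$ over $K_0$. By \cite{Ti}, the Brauer class of $\mathcal D$ is a multiple of that of $\mathcal D'$, so $h$ divides $e$. Hence $e=h$, and $\mathfrak s$ consists of all elements of $\mathcal D$ of reduced trace zero. Therefore $\fb(\Gamma,z)=\fn$.
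\end{proof}

One may ask for the orbit closures of points of $\cS$ with values in an arbitrary complete valued field. Our proof uses the Dieudonn\'e module over $W[[t]]$ both for the convergence of $\cT(\fb)$ and for the lower bound, and it gives no formula for such points.

\end{document}
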